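\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\loc}{\operatorname{loc}}

\title{Sharp regularity for Pucci's equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the optimal interior regularity for Pucci's extremal equation in the plane. It is always better than $C^3$. In every higher dimension solutions need not be $C^{2,1}$, even when the ellipticity ratio is arbitrarily close to one, and a blow-up argument gives the exact order of the loss. For any fixed ratio greater than one, the optimal Evans--Krylov exponent is exponentially small in the dimension. We also obtain $C^{2,1}$ estimates for all rotation invariant uniformly elliptic equations in the plane.
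\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the optimal regularity of solutions to Pucci's extremal equation $\mathcal M^-_{\lambda,\Lambda}(D^2u)=0$, with $0<\lambda<\Lambda$. We write it as
\begin{equation}\label{pucci}
\Delta u=k\|D^2u\|_1\quad\text{in } B_1\subset\R^n,\qquad k:=\frac{\Lambda-\lambda}{\Lambda+\lambda}\in(0,1),
\end{equation}
where $\|M\|_1$ is the sum of the absolute values of the eigenvalues of $M$. Replacing $u$ by $-u$ gives the maximal equation. By the theorem of Evans and Krylov \cite{E82,K82}, solutions are $C^{2,\alpha}$ for some small $\alpha>0$. The operator is not differentiable, so the usual bootstrap stops there.

Equation \eqref{pucci} is the model Bellman equation, and the optimal regularity for such equations is a well-known problem (see \cite[Section 4.5]{FRRO}). For the maximum of two linear operators, Caffarelli, De Silva and Savin \cite{CDS} proved that solutions are $C^{2,1}$ in the plane. Recently, Fern\'andez-Real \cite{FR} found, for each $\sigma\in(0,1)$, two operators in $\R^4$ whose Bellman equation has a homogeneous solution of degree $2+\sigma$. In these examples the operator is chosen together with the solution. For general planar equations, explicit H\"older exponents for the Hessian, all smaller than one, are given in \cite{ACFJK,G25}, and a parabolic counterexample is due to Caffarelli and Stefanelli \cite{CS08}. To our knowledge, it was not known in any dimension $n\ge2$ whether solutions of \eqref{pucci} are $C^{2,1}$.

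We show that the answer is positive for $n=2$ and negative for every $n\ge3$. Let $\alpha_*(n,k)$ be the supremum of the $\sigma>0$ such that all solutions of \eqref{pucci} are locally $C^{2+\sigma}$. In the plane we prove that
\begin{equation}\label{beta}
\boxed{\alpha_*(2,k)=\beta:=\frac{2}{\sqrt{9-8k^2}-1}>1}
\end{equation}
for every $k\in(0,1)$, with an estimate at the endpoint (Theorem \ref{plane}). Thus solutions are always $C^3$, and they become smoother as the ellipticity deteriorates: $\beta\sim\Lambda/(8\lambda)$ as $\Lambda/\lambda\to\infty$. For $n\ge3$ and small $k$ we obtain instead
\begin{equation}\label{twosided}
1-C_nk^2\le\alpha_*(n,k)\le1-\frac{k^2}{10}
\end{equation}
(Theorems \ref{main} and \ref{three}). Finally, for every fixed $k\in(0,1)$,
\begin{equation}\label{expsmall}
\alpha_*(n,k)\le Ce^{-cn},
\end{equation}
where $C,c>0$ depend only on $k$ (Theorem \ref{high}). Both upper bounds come from homogeneous solutions. We do not compute $\alpha_*(n,k)$ exactly for $n\ge3$, nor do we decide whether it is less than one when $n\ge 3$ is fixed and $k$ is close to one.

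Our starting point is the work of dos Prazeres, Teymurazyan and Urbano \cite{PTU} on a nonlocal dead-core problem, which builds on Serra's blow-up method \cite{S15}. They go beyond the Schauder exponent by measuring the growth of a solution at branching points, where it vanishes with its derivatives up to order two, and by excluding the wrong growth through a Liouville-type theorem. We follow this scheme for the lower bound in \eqref{twosided}. Their blow-up limits solve linear equations, whereas ours remain nonlinear, so new Liouville theorems are needed. The first rests on the fact that $\|\cdot\|_1$ is even. At a branching point, the even part of a solution then has relative size $k$, and it acts on the odd part, which contains the resonant cubic terms, only at order $k^2$. The second holds in the plane and is quantitative, which lets us dispense with compactness and reach the endpoint. As in \cite{PTU}, no barriers are involved.

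The planar argument combines two classical ideas. One is the hodograph transformation, used by Iwaniec and Manfredi \cite{IM} to find the optimal regularity of planar $p$-harmonic functions. The other is to compare a solution with an osculating explicit solution and count zeros, as in Finn and Osserman \cite{FO}; see also \cite{GM}. Homogeneous solutions of Pucci's equations in planar cones were studied by Leoni \cite{L17}. Our argument also gives $C^{2,1}$ estimates for \textit{every} rotation invariant uniformly elliptic equation in the plane, with no convexity or differentiability assumption (Theorem \ref{isotropic}).

Section \ref{s2} fixes the notation and recalls the known results we use. The Liouville-type theorems are in Section \ref{s3}, and the regularity estimates in Section \ref{s4}. Section \ref{s5} contains the examples behind \eqref{twosided} and \eqref{expsmall}, and Section \ref{s6} treats rotation invariant operators.

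\section{Notation and auxiliary results}\label{s2}

\subsection{Notation}
For $X,Y\in\Sym(n)$, we set $X:Y=\tr(XY)$ and $|X|^2=X:X$. Note that
\begin{equation}\label{dual}
\|X\|_1=\max\{K:X\ ;\ K\in\Sym(n),\ -I\le K\le I\},
\end{equation}
and $\mathcal M^\pm_{\lambda,\Lambda}(X)=\frac{\Lambda+\lambda}{2}(\tr X\pm k\|X\|_1)$. An operator $F$ is uniformly elliptic with constants $\lambda,\Lambda$ if
$$
\mathcal M^-_{\lambda,\Lambda}(X-Y)\le F(X)-F(Y)\le\mathcal M^+_{\lambda,\Lambda}(X-Y).
$$
For an integer $m\ge0$ and $\nu\in(0,1]$, the symbol $C^{m+\nu}$ stands for $C^{m,\nu}$. We write $f\simeq g$ if $f/g$ lies between two positive constants depending only on $k$. We identify $\R^2$ with $\CC$ and use $\partial_z=\frac12(\partial_1-i\partial_2)$.

We call $x_0$ a \textit{branching point} of $u$ if $D^2u(x_0)=0$. Up to the addition of an affine function, which does not affect \eqref{pucci}, this is the notion used in \cite{PTU}.

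\subsection{Viscosity solutions}
Solutions are understood in the viscosity sense \cite{CC}. A function in $W^{2,p}_{\loc}$, $p>n$, that satisfies \eqref{pucci} almost everywhere is a viscosity solution \cite{Li83}. The next statement collects results of Nirenberg, Evans, Krylov and Caffarelli; see \cite{N53}, \cite[Theorems 6.6 and 8.1]{CC} and \cite[Chapter 4]{FRRO}.

\begin{theorem}\label{EK}
Let $F$ be uniformly elliptic, with $F(0)=0$, and suppose that $F$ is concave or $n=2$. There is $\alpha_0\in(0,1/2)$, depending only on $n,\lambda,\Lambda$, such that if $0<\alpha\le\alpha_0$ and $F(D^2u)=f$ in $B_1$, then
$$
\|u\|_{C^{2+\alpha}(B_{3/4})}\le C\left(\|u\|_{L^\infty(B_1)}+\|f\|_{C^\alpha(B_1)}\right),
$$
where $C$ depends only on $n,\lambda,\Lambda$ and $\alpha$.
\end{theorem}

If, in addition, $f=0$ and $D^2u$ takes values in a compact set near which $F$ is smooth, then Schauder theory gives interior bounds for all derivatives of $u$ (see \cite[Chapters 6 and 17]{GT}).

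\subsection{Quasiregular maps}
The following facts can be found in \cite[Chapters 3 and 5]{AIM}.

\begin{theorem}\label{stoilow}
Let $\Omega\subset\CC$ be a domain and let $h\in C^1(\Omega;\CC)$ satisfy $|h_{\bar z}|\le k|h_z|$. Then $h=g\circ\chi$, where $g$ is holomorphic and $\chi$ is an orientation preserving quasiconformal homeomorphism, with $\chi$ and $\chi^{-1}$ locally H\"older continuous. If $\Omega=\CC$, then $\chi(\CC)=\CC$ and, normalizing $\chi(0)=0$,
$$
\sup_{B_R}|\chi|\le C(k,R)\min_{\partial B_1}|\chi|,\quad\forall R\ge1.
$$
\end{theorem}

\section{Liouville-type results}\label{s3}

\subsection{Arbitrary dimension}
We first identify the equations that arise from \eqref{pucci} by blow-up. Let $\mathcal N$ be the class of functions
\begin{equation}\label{classN}
N(X)=S:X+\|M+\Pi X\Pi\|_1-\|M\|_1,
\end{equation}
where $\Pi$ is an orthogonal projection and $M,S\in\Sym(n)$ satisfy $M=\Pi M\Pi$ and $S^2=I-\Pi$. By \eqref{dual}, the operator $\tr X-kN(X)$ is concave and uniformly elliptic with constants $1-k$, $1+k$.

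\begin{lemma}\label{limits}
For any sequence $M_j\in\Sym(n)$, a subsequence of
$$
N_j(X):=\|M_j+X\|_1-\|M_j\|_1
$$
converges locally uniformly to an element of $\mathcal N$.
\end{lemma}

\begin{proof}
The $N_j$ are equi-Lipschitz and $O(n)$ is compact. We may therefore assume that $M_j=\diag(d_{j1},\dots,d_{jn})$, where each $d_{ji}$ converges in $[-\infty,\infty]$ as $j\to\infty$. Let $\Pi$ project onto the coordinates with a finite limit, let $M=\lim\Pi M_j\Pi$, and let $S$ be the diagonal matrix of the signs of the infinite limits. By \eqref{dual},
$$
N_j(X)=\max_{-I\le K\le I}\Big\{K:X-\sum_i\big(|d_{ji}|-K_{ii}d_{ji}\big)\Big\}.
$$
The terms of the sum are nonnegative and $N_j(X)$ is bounded. Hence any limit $K$ of maximizers has $K_{ii}=S_{ii}$ whenever $S_{ii}=\pm1$. As $-I\le K\le I$, this forces $K=S+\Pi K\Pi$. Conversely, for matrices of this form, the terms with $S_{ii}=\pm1$ vanish for large $j$. Maximizing over $\Pi K\Pi$ gives \eqref{classN}.
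\end{proof}

Let $\alpha_0=\alpha_0(n)$ be the exponent of Theorem \ref{EK} for the constants $1/2$, $3/2$. For $\sigma\in[1/2,1)$, set
$$
\omega(R):=\max\{R^{\alpha_0/2},R^\sigma\},\qquad
\|g\|_\omega:=\sup_{R>0}\frac1{\omega(R)}\Big(\frac1{|B_R|}\int_{B_R}|g|^2\Big)^{1/2}.
$$

\begin{lemma}\label{linear}
Let $Lv=A:D^2v$, where $A$ is constant and $\frac12I\le A\le\frac32I$. If $v\in C^2(\R^n)$ and $\|D^2v\|_\omega<\infty$, then
$$
\|D^2v\|_\omega\le\frac{C}{1-\sigma}\|Lv\|_\omega .
$$
If $v$ is even, then $\|D^2v\|_\omega\le C\|Lv\|_\omega$. Here $C$ depends only on $n$.
\end{lemma}

\begin{proof}
Let $g=Lv$ and assume $\|g\|_\omega\le1$. For $j\in\mathbb Z$, let $g_j$ equal $g$ in $B_{2^{j+1}}\setminus B_{2^j}$ and zero elsewhere. Let $v_j$ be the convolution of $g_j$ with the fundamental solution of $L$, and set $W_j:=D^2v_j-D^2v_j(0)$. Differentiating the kernel gives
$$
|D^iv_j|\le C2^{j(2-i)}\omega(2^j)\quad\text{in } B_{2^{j-1}},\qquad i=2,3,4.
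$$
Put $\ell=2$ if $v$ is even, in which case $D^3v_j(0)=0$, and $\ell=1$ otherwise. If $2^j\ge2R$, then $|W_j|\le C\omega(2^j)(R/2^j)^\ell$ in $B_R$. If $2^j<2R$, the quadratic mean of $W_j$ over $B_R$ is at most $C\omega(2^j)$, because $\|D^2v_j\|_{L^2(\R^n)}\le C\|g_j\|_{L^2(\R^n)}$. Since
$$
t^{\alpha_0/2}\omega(R)\le\omega(tR)\le t^\sigma\omega(R),\quad\forall t\ge1,
$$
the series $W=\sum W_j$ converges in $L^2_{\loc}$, and $\|W\|_\omega\le C/(\ell-\sigma)$. Now $L(D^2v-W)=0$ in $\R^n$ and $\|D^2v-W\|_\omega<\infty$. As $\sigma<1$, the difference is constant, and as $\omega(0^+)=0$, it vanishes.
\end{proof}

\begin{theorem}\label{liouville}
There is $C_n\ge4$, depending only on $n$, with the following property. Let $0<\sigma\le1-C_nk^2$ and $N\in\mathcal N$. If $v\in C^2(\R^n)$ satisfies
$$
\Delta v=kN(D^2v),\qquad D^2v(0)=0,\qquad\sup_{R\ge1}R^{-\sigma}\sup_{B_R}|D^2v|<\infty,
$$
then $v$ is affine.
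\end{theorem}

\begin{proof}
We have $k\le C_n^{-1/2}\le1/2$. Replacing $\sigma$ by $\max\{\sigma,1/2\}$, we may assume that $\sigma\ge1/2$ and $1-\sigma\ge C_nk^2/2$. Below, $c$ and $C$ depend only on $n$, and not on $C_n$. Suppose $v$ is not affine, and normalize $v(0)=|Dv(0)|=0$.

\medskip
\textsc{Step 1.} Set $m(R):=\sup_{B_R}|D^2v|$. Theorem \ref{EK} gives
\begin{equation}\label{EKscaled}
[D^2v]_{C^{\alpha_0}(B_{R/2})}\le CR^{-\alpha_0}m(R),
\end{equation}
so $m(R)\to\infty$ as $R\to\infty$. By the growth assumption, there are arbitrarily large $R_0$ such that $R^{-\sigma}m(R)\le2R_0^{-\sigma}m(R_0)$ for all $R\ge R_0$. We replace $v$ by $v(R_0x)/(R_0^2m(R_0))$, which replaces $M$ by $M/m(R_0)$ in \eqref{classN}. We may thus assume that
$$
\|M\|_1\le k^2,\qquad m(1)=1,\qquad m(R)\le2R^\sigma\quad\text{for } R\ge1.
$$
By \eqref{EKscaled}, $[D^2v]_{C^{\alpha_0}(B_1)}\le C$. Since $D^2v(0)=0$, it follows that
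\begin{equation}\label{normalized}
m(R)+\sqrt{m(R)}\le C\omega(R)\quad\forall R>0,\qquad\|D^2v\|_\omega\ge c.
\end{equation}

\medskip
\textsc{Step 2.} Write the equation as $Lv=kN_0(D^2v)$, where $Lv:=(I-kS):D^2v$ and $N_0(X):=N(X)-S:X$. The function $N_0$ is Lipschitz, $N_0(0)=0$, and
\begin{equation}\label{almosteven}
|N_0(X)-N_0(-X)|\le2\min\{\|M\|_1,\|X\|_1\}\le Ck\sqrt{|X|}.
\end{equation}
The even and odd parts $v^\pm(x):=\frac12(v(x)\pm v(-x))$ satisfy
$$
Lv^\pm(x)=\frac k2\left[N_0(D^2v(x))\pm N_0(D^2v(-x))\right].
$$
Lemma \ref{linear} and \eqref{normalized} give $\|D^2v^+\|_\omega\le Ck$. Next, $D^2v(-x)=-D^2v(x)+2D^2v^+(x)$, so \eqref{almosteven} implies
$$
|Lv^-|\le Ck|D^2v^+|+Ck^2\sqrt{|D^2v|}.
$$
Hence $\|Lv^-\|_\omega\le Ck^2$. Using Lemma \ref{linear} again,
$$
c\le\|D^2v\|_\omega\le Ck+\frac{Ck^2}{1-\sigma}\le\frac{C}{\sqrt{C_n}}+\frac{2C}{C_n},
$$
which is false if $C_n$ is large.
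\end{proof}

\subsection{The plane}
When $n=2$, the eigenvalues of $D^2u$ are $2(u_{z\bar z}\pm|u_{zz}|)$, and \eqref{pucci} is equivalent to $u_{z\bar z}=k|u_{zz}|$. With Section \ref{s6} in mind, we consider $C^2$ solutions of
\begin{equation}\label{beltrami}
u_{z\bar z}=H(|u_{zz}|),
\end{equation}
where $H:[0,\infty)\to\R$ is $k$-Lipschitz, smooth in $(0,\infty)$, and $H(0)=0$. A solution is smooth where $w:=u_{zz}\ne0$. There,
\begin{equation}\label{jet}
w_{\bar z}=H'(|w|)\,|w|_z,\qquad \bar w\,w_z=2|w|\,|w|_z-w\,\overline{w_{\bar z}}.
\end{equation}
Thus $w$ and $|w|_z$ determine $D^2u$ and $D^3u$, and $|D^3u|\le C\big|D|w|\big|$.

\begin{lemma}\label{index}
Let $u$ and $V$ solve \eqref{beltrami} in a domain containing the origin, and suppose $h:=V_z-u_z$ is not constant. Then $|h_{\bar z}|\le k|h_z|$, and the zeros of $h$ are isolated and have positive index. If $u_{zz}(0)\ne0$ and $h=O(|z|^d)$ for an integer $d\ge2$, the index at the origin is at least $d$.
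\end{lemma}

\begin{proof}
The inequality holds because $H$ is $k$-Lipschitz. By Theorem \ref{stoilow}, the zeros of $h$ are isolated, of positive index and of finite order. Under the last assumption, $V-u$ is smooth near the origin and solves there a linear elliptic equation with continuous coefficients and no lower order terms. The first nonconstant term of its Taylor expansion has some degree $d'+1\ge d+1$, and it solves the equation with coefficients frozen at $0$. After a linear change of variables, this term is $\operatorname{Re}z^{d'+1}$. Hence the index of $h$ is $d'$.
\end{proof}

Let $b_*\in(0,1/2)$ be defined by $k(1+2b_*^2)=3b_*$. Then
\begin{equation}\label{bstar}
b_*=\frac{3-\sqrt{9-8k^2}}{4k},\qquad1-2kb_*=\frac1\beta,\qquad k-2b_*=\frac{b_*}\beta.
\end{equation}
The next lemma provides entire solutions with prescribed second and third derivatives at a point.

\begin{lemma}\label{model}
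Let $A(\rho)>0$ and $b(\rho)\in[-b_*,b_*]$ solve
\begin{equation}\label{ode}
\rho A'=(1-2H'b)A,\qquad\rho(Ab)'=(H'-2b)A,\qquad\rho>0,
\end{equation}
and set $Z(\rho,\psi):=A(e^{i\psi}-be^{-2i\psi})$. Then $Z$ is a diffeomorphism of $(0,\infty)\times\R/2\pi\mathbb Z$ onto $\CC\setminus\{0\}$, and there is a solution $U\in C^2(\CC)$ of \eqref{beltrami}, with $U(0)=0$, such that at $z=Z(\rho,\psi)$
\begin{equation}\label{Uz}
U_z=A\Big[\Big(\frac\rho2-Hb\Big)e^{2i\psi}+(H-2\rho b)e^{-i\psi}\Big],\qquad U_{zz}=\rho e^{i\psi}.
\end{equation}
Moreover, let $w_0,g\in\CC\setminus\{0\}$ and $\rho_0=|w_0|$. There are $z_0=Z(\rho_0,\psi_0)$ and $\xi\in\CC$, with $|\xi|\simeq|g|A(\rho_0)/\rho_0$, such that the solution
$$
V(z):=|\xi|^{-2}U(z_0+\xi z)
$$
satisfies $V_{zz}(0)=w_0$ and $\partial_z|V_{zz}|(0)=g$.
\end{lemma}

\begin{proof}
By \eqref{ode}, the Jacobian $J=\operatorname{Im}(\overline{Z_\rho}Z_\psi)$ is
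$$
J=\frac{A^2}\rho\Big[1-4H'b+4b^2+\big(4b-H'(1+4b^2)\big)\cos3\psi\Big].
$$
For $\cos3\psi=\pm1$, the bracket equals $(1\pm2b)^2(1\mp H')$. Hence $J\simeq A^2/\rho$. Also $|Z|\simeq A$ and $\rho A'/A\ge1-k$, so $Z$ is a proper local diffeomorphism into $\CC\setminus\{0\}$. The curves $Z(\rho,\cdot)$ wind once around the origin, so this covering has one sheet.

Let $\Psi$ be the expression proposed for $U_z$. Differentiating and using \eqref{ode}, we find
$$
d\Psi=\rho e^{i\psi}\,dZ+H\,d\overline Z.
$$
As a function of $z$, it therefore satisfies $\Psi_z=\rho e^{i\psi}$ and $\Psi_{\bar z}=H(\rho)$, and it extends to a $C^1$ function on $\CC$. Since $\Psi_{\bar z}$ is real, the form $\Psi\,dz+\overline\Psi\,d\bar z$ is closed. We take $U$ to be its primitive.

The two conditions on $V$ read
$$
\frac{\xi^2}{|\xi|^2}\,\rho_0e^{i\psi_0}=w_0,\qquad\xi\,\rho_z(z_0)=g,\qquad\text{where}\quad\rho_z=\frac{A(e^{-i\psi}+2be^{2i\psi})}{2J}.
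$$
Along $\{\rho=\rho_0\}$, we have $|\rho_z|\simeq\rho_0/A(\rho_0)$, and $e^{i\psi}\rho_z^{-2}$ has winding number $3$. We can thus choose $\psi_0$ at which this function has the same argument as $w_0/g^2$, and then set $\xi=g/\rho_z(z_0)$.
\end{proof}

For Pucci's equation, $H(\rho)=k\rho$. By \eqref{bstar}, the pair $A=\rho^{1/\beta}$, $b=b_*$ solves \eqref{ode}, and we obtain a solution $U$ with
\begin{equation}\label{U}
U_z=\frac{\rho^{1+1/\beta}}{2\beta}\left(e^{2i\psi}+2b_*e^{-i\psi}\right)\quad\text{at}\quad z=\rho^{1/\beta}\left(e^{i\psi}-b_*e^{-2i\psi}\right).
\end{equation}
It is homogeneous of degree $2+\beta$. Since $2b_*<1$, we have $|U_z|\simeq|z|^{1+\beta}$, and $U_z$ has index $2$ at the origin.

\begin{theorem}\label{schwarz}
Let $n=2$ and let $u$ solve \eqref{pucci} in $B_R(x_0)$. If $u_{zz}(x_0)\ne0$, then
\begin{equation}\label{pick}
\big|D|u_{zz}|^{1/\beta}(x_0)\big|^\beta\le CR^{-2-\beta}\sup_{B_R(x_0)}|u|,
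\end{equation}
where $C$ depends only on $k$. In particular, an entire solution with $u=o(|x|^{2+\beta})$ at infinity is a polynomial of degree at most two.
\end{theorem}

\begin{proof}
By scaling and Theorem \ref{EK}, we may assume that $x_0=0$, that $u$ is a solution in $B_2$, and that $|u_z|,|u_{zz}|\le1$ in $\overline{B_1}$. We must bound the left-hand side of \eqref{pick} by a constant. Let $w_0=u_{zz}(0)$ and $g=\partial_z|u_{zz}|(0)$, which we may assume to be nonzero. Take $V$, $z_0$ and $\xi$ from Lemma \ref{model}, with $U$ as in \eqref{U}. Then $|z_0|\le2$ and
$$
|\xi|\simeq|g||w_0|^{1/\beta-1}\simeq\big|D|u_{zz}|^{1/\beta}(0)\big|.
$$
Suppose $|\xi|\ge4$. Then $|V_z(0)|\le C$, while on $\partial B_1$ the function $V_z$ has winding number $2$ and $|V_z|\ge c|\xi|^\beta$. If $|\xi|$ exceeds a constant depending only on $k$, it follows that
$$
h:=V_z-u_z-V_z(0)+u_z(0)
$$
does not vanish on $\partial B_1$ and has winding number $2$ there. On the other hand, $V$ and $u$ have the same second and third derivatives at the origin, by \eqref{jet}. So $h=O(|z|^3)$ and, by Lemma \ref{index}, the indices of the zeros of $h$ in $B_1$ add up to at least $3$. This contradiction proves \eqref{pick}.

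For the last assertion, let $R\to\infty$. Then $|u_{zz}|$ is constant, and $D^3u=0$ by \eqref{beltrami} and \eqref{jet}.
\end{proof}

\section{Improved regularity}\label{s4}

We begin with the lower bound in \eqref{twosided}, allowing a right-hand side. The blow-up scales are selected as in \cite{PTU,S15}.

\begin{theorem}\label{main}
Let $n\ge2$ and $0<\sigma\le1-C_nk^2$, with $C_n$ as in Theorem \ref{liouville}. If $\Delta u-k\|D^2u\|_1=f$ in $B_1$, then
$$
\|u\|_{C^{2+\sigma}(B_{1/2})}\le C\left(\|u\|_{L^\infty(B_1)}+\|f\|_{C^\sigma(B_1)}\right),
$$
where $C$ depends only on $n$, $k$ and $\sigma$.
\end{theorem}

\begin{proof}
Suppose the estimate is false. By Theorem \ref{EK}, there are then solutions $u_j$, with $\|u_j\|_{L^\infty(B_1)}+\|f_j\|_{C^\sigma(B_1)}\le1$, and points $x_j\in B_{1/2}$, such that the quantities
$$
m_j(r):=\sup_{B_r(x_j)}|D^2u_j-D^2u_j(x_j)|,\qquad0<r\le1/4,
$$
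are uniformly bounded, but
$$
\theta(r'):=\sup_j\sup_{r'\le r\le1/4}r^{-\sigma}m_j(r)\longrightarrow\infty\quad\text{as } r'\to0.
$$
The function $\theta$ is finite and nonincreasing. After relabeling the sequence, we find $r_j\ge1/j$ such that
$$
r_j^{-\sigma}m_j(r_j)\ge\tfrac12\theta(1/j)\ge\tfrac12\theta(r_j).
$$
The first inequality forces $r_j\to0$. Let $T_j$ be the second order Taylor polynomial of $u_j$ at $x_j$, and set
$$
v_j(x):=\frac{(u_j-T_j)(x_j+r_jx)}{r_j^2\,m_j(r_j)}.
$$
Then $v_j$, $Dv_j$ and $D^2v_j$ vanish at the origin, and
\begin{equation}\label{growth}
\sup_{B_1}|D^2v_j|=1,\qquad\sup_{B_R}|D^2v_j|\le2R^\sigma\quad\text{for } 1\le R\le\frac1{4r_j}.
\end{equation}
Let $M_j:=D^2u_j(x_j)/m_j(r_j)$. Subtracting the equation at $x_j$ gives
$$
\Delta v_j-k\left(\|M_j+D^2v_j\|_1-\|M_j\|_1\right)=\frac{f_j(x_j+r_jx)-f_j(x_j)}{m_j(r_j)}.
$$
The right-hand side vanishes at the origin, and its $C^\sigma$ seminorm is at most $2/\theta(r_j)\to0$. By Theorem \ref{EK} and \eqref{growth}, a subsequence of $v_j$ converges in $C^2_{\loc}(\R^n)$ to some $v$. By Lemma \ref{limits}, $\Delta v=kN(D^2v)$ for some $N\in\mathcal N$. The limit has a branching point at the origin and satisfies \eqref{growth} for all $R\ge1$. Theorem \ref{liouville} yields $D^2v\equiv0$, contradicting $\sup_{B_1}|D^2v|=1$.
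\end{proof}

In the plane, no restriction on $k$ is needed and we obtain the exact exponent.

\begin{theorem}\label{plane}
Let $n=2$, $k\in(0,1)$, and let $\beta$ be as in \eqref{beta}. If $u$ solves \eqref{pucci}, then
$$
\|u\|_{C^{2+\beta}(B_{1/2})}\le C\|u\|_{L^\infty(B_1)},
$$
where $C$ depends only on $k$. The solution $U$ in \eqref{U} is not in $C^{2+\sigma}(B_{1/2})$ for any $\sigma>\beta$.
\end{theorem}

\begin{proof}
Assume $\|u\|_{L^\infty(B_1)}=1$ and set $\tau:=|u_{zz}|^{1/\beta}$. Its zero set is the set of branching points. By Theorems \ref{EK} and \ref{schwarz}, there is $L=L(k)$ such that $\tau\le L/4$ and $\tau$ is $L$-Lipschitz in $B_{3/4}$.

Let $x\in B_{1/2}$ be such that $r:=\tau(x)/(2L)>0$. In $B_1$, the solution
$$
v(y):=\frac{u(x+ry)-u(x)-rDu(x)\cdot y}{r^2\tau(x)^\beta}
$$
satisfies $2^{-\beta}\le|v_{zz}|\le2^\beta$ and $|v|\le C$. The equation is smooth in this range of Hessians, so $|D^jv(0)|\le C_j$ for every $j$. That is,
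\begin{equation}\label{derivatives}
|D^ju|\le C_j\,\tau^{2+\beta-j}\quad\text{in } B_{1/2}\cap\{\tau>0\},\qquad j\ge2.
\end{equation}
Write $2+\beta=m+\nu$, with $m$ an integer and $\nu\in(0,1]$. The exponent in \eqref{derivatives} is larger than one for $j<m$, and positive for $j=m$. Since $\tau$ is Lipschitz, induction on $j$ shows that $u\in C^m(B_{1/2})$, with $D^ju=0$ at branching points for $2\le j\le m$.

Now let $x,y\in B_{1/2}$, with $\tau(y)\le\tau(x)$. If $|x-y|<\tau(x)/(2L)$, we use \eqref{derivatives} with $j=m+1$ along the segment joining them, and get
$$
|D^mu(x)-D^mu(y)|\le C\tau(x)^{\nu-1}|x-y|\le C|x-y|^\nu.
$$
Otherwise, $|D^mu(x)|+|D^mu(y)|\le C\tau(x)^\nu\le C|x-y|^\nu$. This proves the estimate.

Finally, taking $\psi=0$ and $\psi=\pi$ in \eqref{U}, we find
$$
\Delta U(t,0)=4k(1\mp b_*)^{-\beta}|t|^\beta\quad\text{for } \pm t>0.
$$
This function is homogeneous of degree $\beta$ and is not a polynomial, so it is not $C^\sigma$ near $0$ for any $\sigma>\beta$.
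\end{proof}

\section{Singular solutions in higher dimensions}\label{s5}

A nonzero homogeneous solution of degree $2+\alpha$, with $0<\alpha<1$, shows that $\alpha_*(n,k)\le\alpha$. By adding variables, the same bound holds in all larger dimensions.

\subsection{Dimension three}
We perturb the harmonic polynomial $P:=x_1x_2x_3$. Here $\langle\cdot\rangle$ denotes the average over $\Sph$, and $\|f\|:=\langle f^2\rangle^{1/2}$. On $\Sph$, set
$$
G:=\|D^2P\|_1,\qquad S:=\operatorname{sgn}(D^2P).
$$
Since $\det D^2P=2P$, the matrix $S$ is the gradient of $\|\cdot\|_1$ at $D^2P$ almost everywhere. The function $G$ is even, so there is a unique even solution $Q$ of
$$
(\Delta_{\Sph}+12)Q=G.
$$
For $\varphi\in W^{2,2}(\Sph)$, define
$$
\mathcal J(\varphi):=\int_{\Sph}P\ S:D^2\big(|x|^3\varphi(x/|x|)\big).
$$

\begin{lemma}\label{sign}
We have $\mathcal J(Q)<-1/10$.
\end{lemma}

\begin{proof}
Let $q:=x_1^2x_2^2+x_2^2x_3^2+x_3^2x_1^2$, so that $0\le q\le1/3$ on $\Sph$. Then $Y:=q-1/5$ is a spherical harmonic of degree $4$. The standard formula for the moments of the sphere gives
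\begin{equation}\label{moments}
\int_{\Sph}|P|=1,\qquad\int_{\Sph}|P|q=\frac14,\qquad\langle P^2\rangle=\frac1{105},\qquad\langle Y^2\rangle=\frac4{525}.
\end{equation}
The spherical harmonics of degree less than $6$ that are invariant under signed permutations of the coordinates are spanned by $1$ and $Y$. Therefore
$$
G=\langle G\rangle+\nu Y+R,\qquad Q=\frac{\langle G\rangle}{12}-\frac\nu8Y+Q_R,
$$
where $\nu\in\R$, the functions $R$ and $Q_R$ contain only harmonics of degree at least $6$, and $(\Delta_{\Sph}+12)Q_R=R$. The integrands of $\mathcal J(1)$ and $\mathcal J(Y)$ are invariant under signed permutations, so we compute them in the positive octant.

\medskip
\textsc{Step 1.} There, $M:=D^2P$ has characteristic polynomial $\ell^3-\ell-2P$. It has two negative eigenvalues and a positive one, $\ell\in[1,2/\sqrt3]$, with unit eigenvector $e$. Thus $G=2\ell$ and $S=2e\otimes e-I$. Set
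$$
t:=\ell^2-1\in[0,1/3],\qquad\delta:=2+3t\le3,\qquad c:=e\cdot x,
$$
and note that $2P=\ell t\ge t$. By the Cayley--Hamilton theorem, $\delta\,e\otimes e=M^2+\ell M+tI$. In coordinates, $\delta e_1^2=\ell^2-x_1^2$ and $\delta e_1e_2=x_1x_2+\ell x_3$, and likewise for the other indices. Using $\sum x_i^4=1-2q$ and $\sum x_i^6=1-3q+3P^2$, we obtain
\begin{equation}\label{identities}
\begin{gathered}
\delta c^2=4q+4t+3t^2,\qquad\delta\sum x_i^2e_i^2=t+2q,\\
\delta c\sum x_i^3e_i=2t+2q-2tq-\tfrac12t^2-\tfrac32t^3.
\end{gathered}
\end{equation}

\medskip
\textsc{Step 2.} We have $S:D^2|x|^3=-6(1-c^2)$ and, by \eqref{identities},
$$
1-c^2=\frac13-t+\frac4\delta\Big(\frac13-q\Big)\ge\frac13-2|P|+\frac43\Big(\frac13-q\Big).
$$
Since $\langle G\rangle\ge2$, \eqref{moments} gives
\begin{equation}\label{term1}
\frac{\langle G\rangle}{12}\mathcal J(1)\le-\Big(\frac49-\frac{8\pi}{105}\Big)<-\frac15.
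\end{equation}
Next, let $W:=q(x)/|x|-|x|^3/5$ be the $3$-homogeneous extension of $Y$. Writing $2q=|x|^4-\sum x_i^4$ and using \eqref{identities}, we find on $\Sph$
\begin{align*}
D^2W:e\otimes e&=2-6\sum x_i^2e_i^2+4c\sum x_i^3e_i+q(3c^2-1)-\frac35(1+c^2)\\
&=\frac45+\frac{2t(1-q-t-3t^2)}\delta-3Y(1-c^2)\ \ge\ \frac25,
\end{align*}
because $q,t\le1/3$ and $Y\le2/15$. As $\Delta W=-8Y$ on $\Sph$, it follows that
\begin{equation}\label{term2}
\mathcal J(Y)\ge\int_{\Sph}|P|\Big(\frac45+8Y\Big)=\frac65.
\end{equation}

\medskip
\textsc{Step 3.} The function $G-\frac85|P|=\frac{14}5\ell-\frac45\ell^3$ is concave in $\ell$. It is at least $2$ at both ends of $[1,2/\sqrt3]$, and its maximum is $\frac{28}{15}\sqrt{7/6}<2.02$. Hence
$$
\big|G-\tfrac85|P|-2.01\big|\le0.01.
$$
By \eqref{moments}, $\langle|P|\rangle=1/(4\pi)$ and $\langle|P|Y\rangle=1/(80\pi)$. Taking orthogonal projections, we deduce
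\begin{gather}
\nu\ge\frac85\cdot\frac1{80\pi}\cdot\frac{525}4-0.01\sqrt{\frac{525}4}>\frac23,\label{nu}\\
\|R\|\le\frac85\Big(\frac1{105}-\frac1{16\pi^2}-\frac{525}{4(80\pi)^2}\Big)^{1/2}+0.01<0.065.\nonumber
\end{gather}
In a frame adapted to the sphere, the Hessian of $|x|^3\varphi$ has radial entry $6\varphi$, mixed entries $2\nabla\varphi$, and tangential block $\nabla^2\varphi+3\varphi I$. By Bochner's formula,
$$
\big\langle|D^2(|x|^3\varphi)|^2\big\rangle=\big\langle(\Delta_{\Sph}\varphi)^2+|\nabla\varphi|^2+54\varphi^2\big\rangle.
$$
The eigenvalues $\mu$ of $-\Delta_{\Sph}$ that occur in $R$ satisfy $\mu\ge42$, and for these $(\mu^2+\mu+54)/(\mu-12)^2\le31/15$. Since $|S|^2=3$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{term3}
|\mathcal J(Q_R)|\le4\pi\Big(\frac3{105}\cdot\frac{31}{15}\Big)^{1/2}\|R\|<\frac15.
\end{equation}
Combining \eqref{term1}--\eqref{term3}, we get $\mathcal J(Q)<-\frac15-\frac1{10}+\frac15$.
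\end{proof}

\begin{theorem}\label{three}
There is $k_0>0$ such that, for every $k\in(0,k_0)$, equation \eqref{pucci} has a nonzero solution in $\R^3$ that is homogeneous of degree $\gamma\in(2,3-k^2/10)$. In particular, $C^{2,1}$ regularity fails for these $k$ in every dimension $n\ge3$.
\end{theorem}

\begin{proof}
Call a function \textit{symmetric} if it is invariant under permutations of the coordinates and under changes of sign of two coordinates. The only symmetric spherical harmonics of degree $3$ are the multiples of $P$. Hence
$$
(\chi,\mu)\longmapsto(\Delta_{\Sph}+12)\chi+\mu P
$$
is an isomorphism from $\{\chi\in W^{2,4}(\Sph)\text{ symmetric},\ \langle\chi P\rangle=0\}\times\R$ onto the symmetric functions in $L^4(\Sph)$.

Let $\mathcal H_\gamma\varphi$ be the restriction to $\Sph$ of the Hessian of $|x|^\gamma\varphi(x/|x|)$. The operator $\mathcal H_\gamma:W^{2,4}\to L^4$ is bounded and polynomial in $\gamma$. We look for $u=|x|^\gamma(P+\chi)(x/|x|)$, with $\gamma$ near $3$ and $\gamma(\gamma+1)=12+\mu$. The equation becomes
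\begin{equation}\label{LS}
(\Delta_{\Sph}+12)\chi+\mu P=k\|\mathcal H_\gamma(P+\chi)\|_1-\mu\chi.
\end{equation}
On a ball of radius $Ck$ about the origin, the right-hand side is $kG+O(k^2)$ in $L^4$ and has Lipschitz constant $O(k)$. For $C$ large and $k$ small, the contraction principle gives a solution, and
$$
(\chi,\mu)=k(Q,0)+O(k^2).
$$
The corresponding $u$ is in $W^{2,4}_{\loc}(\R^3)$ and satisfies \eqref{pucci} almost everywhere, so it is a viscosity solution.

It follows that $\mathcal H_\gamma(P+\chi)=D^2P+k\mathcal H_3Q+O(k^2)$ in $L^4$. We test \eqref{LS} with $P$ and use $\langle PG\rangle=0$. By dominated convergence,
$$
\frac\mu{105}=k\big\langle P\big(\|D^2P+k\mathcal H_3Q\|_1-G\big)\big\rangle+O(k^3)=\frac{k^2}{4\pi}\mathcal J(Q)+o(k^2).
$$
Therefore
$$
\gamma=3+\frac\mu7+O(\mu^2)=3+\frac{15}{4\pi}\mathcal J(Q)\,k^2+o(k^2),
$$
and Lemma \ref{sign} concludes the proof, since $15>4\pi$.
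\end{proof}

\subsection{Large dimensions}
The next result holds for any ellipticity ratio and implies \eqref{expsmall}.

\begin{theorem}\label{high}
Let $a:=\Lambda/\lambda>1$ and $d:=1-1/a$, and let $m$ be an integer such that
$$
\alpha_1:=\frac{24a}d\exp\Big(-\frac{d^2m}{72a}\Big)\le1.
$$
Then \eqref{pucci} has a nonzero solution in $\R^{2m}$ that is homogeneous of degree $2+\alpha$, for some $\alpha\in(0,\alpha_1)$.
\end{theorem}

\begin{proof}
The assumption implies $md\ge12a$. Let $\phi(t):=\min\{t,at\}$, and let $\mathcal P(X)$ be the sum of $\phi$ over the eigenvalues of $X$. The equation is $\mathcal P(D^2u)=0$.

\medskip
\textsc{Step 1.} We reduce the problem to an ODE. Let $\alpha\in[0,\alpha_1]$, $\theta\in(0,\pi/2)$ and $e:=(-\sin\theta,\cos\theta)$. Given $p,q\in\R$, set $E:=\phi(p)+\phi(q)$, and let $\kappa$ be the unique solution of
\begin{equation}\label{kappa}
\mathcal P\big((1+\alpha)\diag(p,q)-\kappa\,e\otimes e\big)+(m-1)E=0.
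\end{equation}
By ellipticity, $\kappa$ is a locally Lipschitz function of $(\alpha,\theta,p,q)$, and $\kappa=\eta E$ with $m/a\le\eta\le m+1$. Hence the problem
\begin{equation}\label{system}
p'=(\kappa-\alpha p)\tan\theta,\qquad q'=(\alpha q-\kappa)\cot\theta,\qquad p(\tfrac\pi4)=q(\tfrac\pi4)=1,
\end{equation}
has a unique solution in $(0,\pi/2)$. It depends continuously on $\alpha$, never reaches $(0,0)$, and satisfies $p(\frac\pi2-\theta)=q(\theta)$.

For $(x,y)\in\R^m\times\R^m$, put $r=|x|$, $s=|y|$ and $\tan\theta=s/r$. Extend $p$ and $q$ as $\alpha$-homogeneous functions of $(r,s)$. On the unit circle, \eqref{system} says that $p_s=\kappa s$ and $q_r=\kappa r$. Consequently,
$$
u:=\frac{r^2p+s^2q}{2+\alpha}
$$
satisfies $u_r=rp$ and $u_s=sq$, and its Hessian in $(r,s)$ on the unit circle is the $2\times2$ matrix in \eqref{kappa}. The other eigenvalues of $D^2u$ are $p$ and $q$, each repeated $m-1$ times. So $\mathcal P(D^2u)=0$ where $rs\ne0$. If $p$ and $q$ stay bounded as $\theta\to0$, then $u\in W^{2,\infty}_{\loc}(\R^{2m})$, because $\{rs=0\}$ has codimension $m\ge2$. In that case $u$ is an entire solution.

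Where $q\ne0$, the ratio $z:=p/q$, viewed as a function of $T:=\tan^2\theta$, satisfies
\begin{equation}\label{riccati}
2T(1+T)\frac{dz}{dT}=\eta\,\frac Eq\,(T+z)-\alpha z(1+T).
\end{equation}

\medskip
\textsc{Step 2.} We claim that if $E>0$ in $(0,\pi/4]$, then $\alpha<\alpha_1$. At a point where $p=q$, we have $p>0$ and $\kappa>\alpha p$, so $(q-p)'<0$. Therefore $q>p$ in $(0,\pi/4)$. Together with $E>0$, this gives $q>0$ and $\zeta:=z+1/a>0$. Moreover, $E/q=1+\phi(z)\ge\zeta$. For $1-2d/3\le T\le1$ we have $T+z\ge d/3$, so the right-hand side of \eqref{riccati} is at least
$$
\frac{md}{3a}\zeta-2\zeta+\frac\alpha a\ge\frac{md}{6a}\zeta+\frac\alpha a.
$$
Thus $d\zeta/dT\ge\frac{md}{24a}\zeta+\frac\alpha{4a}$ on this interval. Using the second term on its first half and the first term on its second half, we get
$$
2>\zeta|_{T=1}\ge\frac{\alpha d}{12a}\exp\Big(\frac{d^2m}{72a}\Big),
$$
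which is the claim.

\medskip
\textsc{Step 3.} Let $\mathcal A^-$ be the set of $\alpha\in[0,\alpha_1]$ for which $E<0$ somewhere in $(0,\pi/4)$. It is relatively open. At a zero of $E$ we have $\kappa=0$, $pq<0$ and
$$
E'=\alpha\,\phi(q)(\tan\theta+\cot\theta).
$$
If $\alpha>0$, then $E$ changes sign there. If $\alpha=0$, such a point is an equilibrium of the system and cannot be reached. Hence $0\notin\mathcal A^-$, and $E>0$ in $(0,\pi/4]$ whenever $\alpha\notin\mathcal A^-$. By Step 2, $\alpha_1\in\mathcal A^-$.

Let $\mathcal A^+$ be the set of $\alpha\in[0,\alpha_1]\setminus\mathcal A^-$ for which $q>2a|p|$ at some point with $T<1/(4a)$. For such $T$, and any $\alpha\in[0,\alpha_1]$, the cone $\{q>2a|p|\}$ is invariant as $T$ decreases. Indeed, on its boundary $E/q\ge1/2$ and $z(T+z)\ge z^2/2$, so that \eqref{riccati} and $m>8a$ give $z\,dz/dT>0$. Since $E>0$ in this cone, $\mathcal A^+$ is relatively open as well.

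It follows that $\alpha:=\inf\mathcal A^-$ belongs to neither set. For this value we have $\alpha<\alpha_1$, $E>0$, and $q\le2a|p|$ near $\theta=0$. As $E>0$ implies $q\ge-|p|$, we obtain $|q|\le2a|p|$ there, and \eqref{system} gives $|p'|\le C|p|$. So $p$ and $q$ are bounded, and $u$ is an entire solution.

Finally, suppose $\alpha=0$. Then $D^2u$ is $0$-homogeneous and, by Theorem \ref{EK}, continuous. So $u$ is a quadratic form, and the initial condition forces $u=(r^2+s^2)/2$. This is not a solution, and therefore $\alpha>0$.
\end{proof}

\section{Rotation invariant case}\label{s6}

The planar argument is not limited to Pucci's operator. For a general $H$, the explicit solution \eqref{U} is replaced by a monotonicity property of the system \eqref{ode}.

\begin{theorem}\label{isotropic}
Let $F:\Sym(2)\to\R$ be uniformly elliptic, with $F(O^TXO)=F(X)$ for every rotation $O$. If $F(D^2u)=0$ in $B_1$, then
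$$
\|u\|_{C^{2,1}(B_{1/2})}\le C\left(\|u\|_{L^\infty(B_1)}+|F(0)|\right),
$$
where $C$ depends only on $\lambda$ and $\Lambda$.
\end{theorem}

\begin{proof}
\textsc{Step 1.} Subtracting a multiple of $|x|^2$ from $u$, we may assume $F(0)=0$. Define $H(\rho)$ by $F(2\diag(H+\rho,H-\rho))=0$. By ellipticity, the difference $X$ of two zeros of $F$ satisfies $|\tr X|\le k\|X\|_1$. Hence $H$ is $k$-Lipschitz, $H(0)=0$, and $u$, which is $C^2$ by Theorem \ref{EK}, solves \eqref{beltrami}.

Approximate $H$ locally uniformly by smooth $k$-Lipschitz functions that vanish near $0$ and are constant near infinity. The corresponding equations are smooth and uniformly elliptic. Their solutions in $B_{3/4}$ with boundary values $u$ are smooth, and they converge to $u$ by the comparison principle. So we may assume that $H$ has these properties and that $u$ is smooth.

By \eqref{jet}, Theorem \ref{EK} and scaling, it suffices to prove the following: if $u$ is a solution in $B_2$, with $|D^2u|\le1$ and $w_0:=u_{zz}(0)\ne0$, then $g:=\partial_z|u_{zz}|(0)$ satisfies $|g|\le C(k)$. Indeed, the resulting bound for $D^3u$ extends to the closure of $\{u_{zz}\ne0\}$, and $D^3u=0$ elsewhere. We assume $g\ne0$.

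\medskip
\textsc{Step 2.} Solve \eqref{ode} with $A=\rho$ and $b=0$ for small $\rho$. Then
$$
\rho b'=H'(1+2b^2)-3b.
$$
By the definition of $b_*$, we have $|b|\le b_*$, and hence $A>0$, for all $\rho$. Furthermore,
\begin{equation}\label{monotone}
\rho\frac d{d\rho}\log\frac{A\sqrt{1+2b^2}}\rho=-\frac{6b^2}{1+2b^2}\le0.
\end{equation}
Take $V$, $\rho_0$, $\psi_0$, $z_0$ and $\xi$ from Lemma \ref{model}. By \eqref{ode} and \eqref{monotone},
$$
|Z_\rho|\le\frac{4A}\rho\le\frac{CA(\rho_0)}{\rho_0}\le\frac{C|\xi|}{|g|}\quad\text{for } \rho\ge\rho_0.
$$
The point $z_1$ defined by $z_0+\xi z_1=Z(\rho_0+|g|,\psi_0)$ therefore satisfies
\begin{equation}\label{z1}
|z_1|\le R,\qquad|V_{zz}(z_1)-V_{zz}(0)|=|g|,
\end{equation}
for some $R=R(k)\ge1$.

\medskip
\textsc{Step 3.} Let $T$ be the second order Taylor polynomial of $V$ at the origin, which is also a solution, and set $\Phi:=(V-T)_z$. For large $\rho$, both $A/\rho$ and $\rho^2Ab$ are constant. By \eqref{Uz}, $\Phi=c_0z^2+O(|z|)$ at infinity, with $c_0\ne0$. By Lemma \ref{index}, $\Phi$ has index at least $2$ at the origin. Its holomorphic factor in Theorem \ref{stoilow} is thus a polynomial of degree two with a double zero, so $\Phi=c_1\chi^2$, where $\chi(0)=0$. We apply Theorem \ref{EK} to $V-T$ in $B_{2R}$. With \eqref{z1} and Theorem \ref{stoilow}, this gives
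$$
|g|\le C\sup_{B_{2R}}|\Phi|\le C\min_{\partial B_1}|\Phi|.
$$
The function $h:=V_z-u_z-V_z(0)+u_z(0)$ satisfies $|h-\Phi|\le C$ on $\partial B_1$, because $|D^2u|\le1$. If $|g|$ is large, $h$ has winding number $2$ on $\partial B_1$, like $\Phi$. Since $h=O(|z|^3)$ by \eqref{jet}, this contradicts Lemma \ref{index}.
\end{proof}

\begin{remark}
In Theorem \ref{isotropic}, one cannot replace $C^{2,1}$ by $C^3$. With the notation of the proof of Theorem \ref{high}, consider the radial solution of $\mathcal P(D^2u)=1$ near $r=1$, with $u'(1)=0$. It satisfies $u''=1-\phi(u'/r)$, and $u'/r$ has a simple zero at $r=1$. Hence $u''$ has a corner there.
\end{remark}

\end{document}
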